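\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}
\title{Surjunctivity of Symbolic Algebraic Varieties over Arbitrary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any group and $A$ any irreducible complex algebraic variety. We show that every injective algebraic cellular automaton $A^\Gamma\to A^\Gamma$ is surjective. Gromov proved this for sofic groups and left open whether a hypothesis on the group is needed; our theorem says that for irreducible alphabets none is. The dimension counts that a sofic approximation would provide are replaced by von Neumann dimensions, first for the Jacobian at a random configuration and then for the cohomology of $A^\Gamma$.
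\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ax--Grothendieck theorem \cite{Ax} states that an injective regular self-map of a complex algebraic variety is surjective. Gromov \cite{Gromov1} studied its analogue for the infinite product $A^\Gamma$ of copies of a variety $A$ indexed by a group. The maps in question are the \emph{algebraic cellular automata}: shift-equivariant maps for which each coordinate of the output is a regular function of finitely many coordinates of the input. He proved that injectivity implies surjectivity when $\Gamma$ can be approximated by finite models. He introduced the groups now called sofic \cite{Weiss} for this purpose, and left open whether the conclusion holds for all groups. For finite $A$ this is the surjunctivity problem of Gottschalk \cite{Gott}.

Later work on the problem has kept a hypothesis on the group. Ceccherini-Silberstein, Coornaert and Phung treated very general alphabets over locally residually finite groups \cite{CC2,CCP1}. Phung \cite{Phung} used reduction modulo primes to show that a one-sided algebraic inverse is two-sided, provided that $\Gamma$ is surjunctive in Gottschalk's sense. The notable exception is that of \emph{linear} automata over $\CC$. There the statement is equivalent to the stable finiteness of $\CC(\Gamma)$ (see \cite{CC1}), which Kaplansky \cite{Kap} proved for every group. To our knowledge, the problem for arbitrary groups was open already for polynomial automata on $\CC^\Gamma$.

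The natural invariant to bring to this problem is dimension per site, that is, mean dimension \cite{Gromov2}. Its definition again requires finite models. However, for a compact abelian group with $\Gamma$ acting by automorphisms, mean dimension is computed by a formula that requires none. Li and Liang \cite{LiLiang} showed for amenable $\Gamma$ that it is the von Neumann--L\"uck rank of the dual module. Hayes \cite{Hayes} proved the corresponding formula for metric mean dimension, for sofic $\Gamma$ and finitely generated modules (see also \cite{LiLiang2}). The idea of \cite{Hayes} is that the number of parameters per site in a space of solutions can be read from the spectral measure, near zero, of the linear operator that defines it. In a similar spirit, we take the von Neumann rank of the Jacobian of a nonlinear map as the definition of dimension per site. The covering number estimates of \cite{Hayes}, which are where soficity enters, are then not needed.

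Our main result, Theorem \ref{T:main}, is that \emph{for every group $\Gamma$ and every irreducible complex variety $A$, an injective algebraic cellular automaton $A^\Gamma\to A^\Gamma$ is surjective}. The variety may be singular and need not be complete. If it is normal, the inverse is again an algebraic cellular automaton. We say nothing new about reducible alphabets, which include the finite sets of Gottschalk's problem.

A dimension count alone cannot prove this. It shows that the image is dense (Section \ref{S:rank}), but the image could still omit a subvariety at each site. In Section \ref{S:inverse} we show that, for normal $A$, the inverse is regular on the image. In Section \ref{S:smooth} we treat smooth $A$. An omitted subvariety would contribute a nonzero projective summand to a finitely generated module built from the cohomology of $A^\Gamma$, and von Neumann--L\"uck rank rules this out. In Section \ref{S:main} we regard the singular coordinates of a configuration as a dilute gas, and compute its pressure in two ways as a formal power series.

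Several of the techniques have precedents. The trace inequalities in Proposition \ref{P:rank} are of the kind used for amenable groups by Cheeger and Gromov \cite{CG} and by Elek \cite{Elek}. Proving the theorem of Ax through the homology of the omitted set goes back to Borel \cite{Borel}. The use of M\"obius inversion to organize a cluster expansion is from Koteck\'y and Preiss \cite{KP}, and the final step is an instance of the mass transport principle \cite{BLPS}.

\subsection{Notation and Terminology}
A \emph{variety} is a reduced separated scheme of finite type over $\CC$, identified with its set of complex points. Open, closed and dense refer to the Zariski topology. Cohomology is singular cohomology with rational coefficients. Throughout, $A$ is an irreducible variety of dimension $n$.

The identity of $\Gamma$ is $e$, and $\Gamma$ acts on $A^\Gamma$ by $(gx)(h)=x(g^{-1}h)$. We identify $A^{gF}$ with $A^F$ by translation, write $F^c=\Gamma\setminus F$, and let $\pr_e$ denote the coordinate at $e$.

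\section{Preliminaries and the Cancellation Lemma}

\subsection{Algebraic Cellular Automata}

\begin{definition}
Let $M\subseteq\Gamma$ be finite with $e\in M$, and let $\mu\colon A^M\to A$ be a morphism. The \emph{algebraic cellular automaton} with local rule $\mu$ is the map $\tau\colon A^\Gamma\to A^\Gamma$ given by
\[\tau(x)(g)=\mu(x|_{gM}).\]
For finite $F\subseteq\Gamma$, we let $\tau_F\colon A^{FM}\to A^F$ be the morphism given by the same formula.
\end{definition}

Let $\Lambda$ be the subgroup generated by $M$. Then $\tau$ is a product, over the left cosets of $\Lambda$, of copies of the automaton on $A^\Lambda$ with the same rule. \emph{We therefore assume from now on that $\Gamma$ is countable.} The next lemma is standard (compare \cite{Gromov1,CC2,CCP1}).

\begin{lemma}\label{L:local}
Suppose that $\tau$ is injective. Then $\mu$ is dominant, and there is a finite set $N\ni e$ such that $\pr_e$ is constant on the fibers of $\tau_N$. If $Y$ is the closure of $\tau_N(A^{NM})$, there is a rational map $\varphi\colon Y\dashrightarrow A$ with $\varphi\circ\tau_N=\pr_e$.
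\end{lemma}

\begin{proof}
Restricting $\tau$ to constant configurations shows that $a\mapsto\mu(a,\dots,a)$ is injective. It is therefore dominant, and so is $\mu$.

If no $N$ works, then every finite subfamily of the constructible conditions
\[x(e)\ne x'(e),\qquad \tau(x)(g)=\tau(x')(g)\quad(g\in\Gamma)\]
has a solution. There are countably many conditions and unknowns, and the field $\CC$ is $\aleph_1$-saturated \cite[Section 4.3]{Marker}. So the whole family has a solution, contrary to injectivity.

Let $Y'\subseteq Y\times A$ be the closure of the image of $(\tau_N,\pr_e)$. This image contains a dense open subset of $Y'$, on which the projection to $Y$ is injective. In characteristic zero it follows that $Y'\to Y$ is birational, and this gives $\varphi$.
\end{proof}

\subsection{Von Neumann--L\"uck Rank}
Let $L(\Gamma)$ be the group von Neumann algebra. For a $\QQ(\Gamma)$-module $B$, put
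\[\vr(B)=\dim_{L(\Gamma)}\bigl(L(\Gamma)\otimes_{\QQ(\Gamma)}B\bigr),\]
using L\"uck's dimension function \cite[Chapter 6]{Luck}. This is additive on direct sums and finite on finitely generated modules. The following is a form of Kaplansky's theorem.

\begin{lemma}[The Cancellation Lemma]\label{L:cancel}
Let $B$ be a finitely generated $\QQ(\Gamma)$-module and $C$ a projective one. If $B\cong B\oplus C$, then $C=0$.
\end{lemma}

\begin{proof}
Since $\vr(B)<\infty$, we have $\vr(C)=0$. As $C$ is finitely generated and projective, $C\cong\QQ(\Gamma)^{\oplus r}p$ for an idempotent matrix $p$. If $p\ne0$, then $L(\Gamma)^{\oplus r}p$ is a nonzero finitely generated projective module. It has positive dimension because the trace is faithful.
\end{proof}

We will also use that a $\QQ(\Gamma)$-module induced from a finite subgroup is projective. This follows from Maschke's theorem.

\section{The Von Neumann Rank of an Automaton}\label{S:rank}

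Assume in this section that $\mu$ is dominant. Let $\mathcal F=\bigcup_F\CC(A^F)$ be the field of rational functions of finitely many coordinates. Fix a transcendence basis $t_1,\dots,t_n$ of $\CC(A)$, and define elements of $\mathcal F$ by
\[x_{g,i}=t_i(x(g)),\qquad y_{g,i}=t_i(\tau(x)(g)).\]
The $x_{g,i}$ form a transcendence basis of $\mathcal F$, so we can write
\[dy_{g,i}=\sum_{h\in gM}\sum_{j=1}^nJ_{(g,i),(h,j)}\,dx_{h,j},\qquad J_{(g,i),(h,j)}\in\mathcal F.\]
The field generated by the point $\tau(x)(g)$ is algebraic over $\CC(y_{g,1},\dots,y_{g,n})$. By the Jacobian criterion, the number
\[r(F)=\dim\overline{\tau_F(A^{FM})}\]
is therefore the rank over $\mathcal F$ of the rows of $J$ indexed by $F\times\{1,\dots,n\}$.

Fix a Borel probability measure $\nu$ on $A$ that vanishes on proper subvarieties, for instance Lebesgue measure on a coordinate ball in the smooth locus. Choose $x$ at random according to $\nu^{\otimes\Gamma}$. By Fubini's theorem, each nonzero element of $\mathcal F$ is almost surely defined and nonzero at $x$. Hence each finite set of rows of $J(x)$ almost surely has the same rank as it has over $\mathcal F$. Divide each row of $J(x)$ by one plus its $\ell^1$-norm. Each column has at most $n|M|$ nonzero entries, so the result is an operator $T_x$ on $\ell^2(\Gamma)^{\oplus n}$ whose norm is bounded independently of $x$.

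Let $\lambda$ be the left regular representation on $\ell^2(\Gamma)^{\oplus n}$. The bounded measurable fields of operators $S$ with $S_{gx}=\lambda(g)S_x\lambda(g)^{-1}$ form a von Neumann algebra, namely the $n\times n$ matrices over the group measure space algebra of the Bernoulli shift. It contains $T$ and has the trace
\[\tr(S)=\EE\sum_{i=1}^n\ip{S_x\delta_{e,i},\delta_{e,i}},\qquad \tr(1)=n.\]

\begin{definition}
The \emph{von Neumann rank} of $\tau$ is $\vr(\tau)=n-\tr\bigl(\chi_{\{0\}}(|T|)\bigr)$.
\end{definition}

The choices of $t_i$ and $\nu$ are fixed, and we will not need to compare different ones. The next proposition is our substitute for the equality of mean dimension and von Neumann--L\"uck rank. If $\Gamma$ is amenable, it shows that $r(F)/|F|\to\vr(\tau)$ along F\o lner sets. For us the point is that the lower bound has no boundary term.

\begin{proposition}\label{P:rank}
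For every finite $F\subseteq\Gamma$,
\[|F|\vr(\tau)\le r(F)\le|FM|\vr(\tau).\]
\end{proposition}

\begin{proof}
Let $P$ be the projection onto the closure of the image of $T^*$, and $P'$ the projection onto $\ker T^*$. Then $\tr(P)=\vr(\tau)$. The polar decomposition of $T$ shows that $P$ is equivalent to $1-P'$, so $\tr(P')=n-\vr(\tau)$.

If a subspace of $\ell^2(E)^{\oplus n}$, with $E$ finite, lies in the range of a projection $Q$, then its dimension is at most $\sum_{g\in E}\sum_i\ip{Q\delta_{g,i},\delta_{g,i}}$. Almost surely, the space $\ker T_x^*\cap\ell^2(F)^{\oplus n}$ has dimension $n|F|-r(F)$, and $T_x^*(\ell^2(F)^{\oplus n})\subseteq\ell^2(FM)^{\oplus n}$ has dimension $r(F)$. Taking expectations gives
\[n|F|-r(F)\le|F|\tr(P'),\qquad r(F)\le|FM|\tr(P).\qedhere\]
\end{proof}

\begin{cor}\label{C:dominant}
If $\tau$ is injective, then $\vr(\tau)=n$ and every $\tau_F$ is dominant.
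\end{cor}

\begin{proof}
By Lemma \ref{L:local}, each $x_{h,j}$ is algebraic over the field generated by the $y_{g,i}$ with $g\in hN$. So $dx_{h,j}$ is a finite $\mathcal F$-linear combination of the $dy_{g,i}$. Almost surely, then, every $\delta_{h,j}$ lies in the image of $T_x^*$. Thus $\vr(\tau)=n$, and $r(F)\ge n|F|$ by Proposition \ref{P:rank}.
\end{proof}

\section{Regularity of the Inverse}\label{S:inverse}

By Lemma \ref{L:local} and Corollary \ref{C:dominant}, an injective automaton satisfies the following conditions for some finite $N\ni e$:
\begin{enumerate}
\item[(a)] every $\tau_F$ is dominant;
\item[(b)] there is a rational map $\varphi\colon A^N\dashrightarrow A$ with $\varphi\circ\tau_N=\pr_e$;
\item[(c)] $\pr_e$ takes finitely many values on each fiber of $\tau_N$.
\end{enumerate}
We work with these conditions rather than injectivity because they pass to the normalization of $A$.

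\begin{lemma}\label{L:fibers}
Assume (a) and (c). Then every irreducible component $W$ of a fiber $\tau_F^{-1}(q)$ has dimension $n(|FM|-|F|)$.
\end{lemma}

\begin{proof}
The dimension is at least this large by the theorem on dimensions of fibers. For the upper bound, put $E=FM$ and $G=EM^{-1}$, so that $G\supseteq F$. Let $k\subseteq\CC$ be a countable algebraically closed field over which $A,\mu,q$ and $W$ are defined. By (c), for every $z\in A^\Gamma$ the field $k(z)$ is algebraic over $k(\tau(z))$. Indeed, $z(g)$ has a finite orbit under the automorphisms of $\CC$ that fix $k(\tau(z))$.

Choose $x^0\in A^\Gamma$ whose coordinates are independent generic points of $A$ over $k$. By (a), the same is true of $y^0=\tau(x^0)$. Let $x$ agree with $x^0$ off $E$, with $x|_E$ a generic point of $W$ over $k(x^0|_{E^c})$, and put $y=\tau(x)$. Then $y$ and $y^0$ have the same restriction $b$ to $G^c$, and $k(b)\subseteq k(x|_{E^c})$. Let $d=\trdeg k(x|_{E^c})/k(b)$. We have
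\[d+n|E|=\trdeg k(x^0)/k(b)=\trdeg k(y^0)/k(b)=n|G|.\]
Since $y|_F=q$ is defined over $k$, we also have
\[d+\dim W=\trdeg k(x)/k(b)=\trdeg k(y)/k(b)\le n(|G|-|F|).\]
Subtracting completes the proof.
\end{proof}

\begin{proposition}\label{P:inverse}
Suppose that $A$ is normal and that (a)--(c) hold. Let $\Omega\subseteq A^N$ be the open set on which $\varphi$ is defined, and let
\[U=\{y\in A^\Gamma:y|_{gN}\in\Omega\text{ for all }g\in\Gamma\}.\]
Then $\tau$ is a bijection of $A^\Gamma$ onto $U$, with inverse $\Phi(y)(g)=\varphi(y|_{gN})$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:fibers}, $\tau_N$ is a dominant equidimensional morphism from an irreducible variety to the normal variety $A^N$. By Chevalley's criterion \cite[14.4.4]{EGA}, such a morphism is open.

Let $p\in A^{NM}$ and $q=\tau_N(p)$. Let $h$ be a regular function on an affine neighborhood of $p(e)$, and let $f=h\circ\varphi\in\CC(A^N)$. By (b), $f\circ\tau_N$ is regular on an open neighborhood $O$ of $p$. Suppose that $f$ has a pole along a prime divisor through $q$. Then the open set $\tau_N(O)$ contains a point of that divisor at which $1/f$ is regular and vanishes. This contradicts the regularity of $f\circ\tau_N$ on $O$. By normality, $f$ is regular at $q$. Letting $h$ range over affine coordinates shows that $q\in\Omega$.

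Thus $\tau(A^\Gamma)\subseteq U$, and $\Phi\circ\tau$ is the identity by (b). The morphisms
\[y\mapsto\mu\bigl((\varphi(y|_{mN}))_{m\in M}\bigr)\qquad\text{and}\qquad y\mapsto y(e)\]
agree on the image of $\tau_{MN}$, which is dense in $A^{MN}$. They therefore agree wherever the first is defined. So $\tau\circ\Phi$ is the identity on $U$.
\end{proof}

\section{Smooth Alphabets}\label{S:smooth}

In this section an \emph{algebra} is a graded-commutative $\QQ$-algebra $R$ with $R_0=\QQ$ and nothing in negative degrees. We write $R^+$ for the part of positive degree and call $R^+/(R^+)^2$ the space of \emph{indecomposables}. Let $R^{\otimes\Gamma}$ be the direct limit of the graded tensor products $R^{\otimes F}$ over finite $F$, with $\Gamma$ permuting the factors. We record two facts.
\begin{enumerate}
\item[(i)] In each positive degree, $R^{\otimes\Gamma}$ is a projective $\QQ(\Gamma)$-module. Indeed, its positive part is the direct sum of the spaces $(R^+)^{\otimes F}$ over nonempty finite sets $F$, and such sets have finite stabilizers.
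\item[(ii)] The indecomposables of $R^{\otimes\Gamma}$ form the module $\QQ(\Gamma)\otimes R^+/(R^+)^2$. It is free, and it is finitely generated when $R$ is finite-dimensional.
\end{enumerate}
The homogeneous parts of $R^{\otimes\Gamma}$ are usually not finitely generated, so the next lemma does not follow at once from Lemma \ref{L:cancel}.

\begin{lemma}\label{L:hopf}
Let $R$ be a finite-dimensional algebra. Every surjective, degree-preserving, $\Gamma$-equivariant algebra endomorphism $\theta$ of $R^{\otimes\Gamma}$ is injective.
\end{lemma}

\begin{proof}
Write $R=S'/I'$, where $S'$ is the free graded-commutative algebra on the indecomposables of $R$. The ideal $I'$ is finitely generated. Then $R^{\otimes\Gamma}=S/I$, where $S=(S')^{\otimes\Gamma}$ is again free and $I$ is generated by the translates of $I'$. In particular, $I/S^+I$ is a finitely generated $\QQ(\Gamma)$-module.

Lift $\theta$ to an equivariant graded endomorphism $\tilde\theta$ of $S$ by choosing lifts on the generators at $e$. The map induced on indecomposables is a surjective endomorphism of a finitely generated free module. Its kernel is a projective direct summand, which vanishes by Lemma \ref{L:cancel}. Since $S$ is free, filtering by powers of $S^+$ shows that $\tilde\theta$ is an automorphism.

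Let $k\ge1$, and suppose that $\theta$ is injective in degrees less than $k$. Then $\tilde\theta(I_j)=I_j$ for $j<k$, and so $\tilde\theta$ maps $D=(S^+I)_k$ onto itself. Let $C$ be the kernel of $\theta$ in degree $k$. By (i), the surjection $\theta$ splits in this degree, so $C$ is projective. Hence the exact sequence
\[0\longrightarrow I_k/D\longrightarrow\tilde\theta^{-1}(I_k)/D\longrightarrow C\longrightarrow0\]
splits. The map $\tilde\theta$ identifies its middle term with the finitely generated module $I_k/D$. By Lemma \ref{L:cancel}, $C=0$, and the lemma follows by induction.
\end{proof}

We need one result from Hodge theory. For a smooth variety $Y$, let $H_{\mathrm{pure}}(Y)$ be the image of $H^*(\overline Y)\to H^*(Y)$, where $\overline Y$ is a smooth compactification. By Deligne \cite[Corollaire 3.2.17]{Deligne}, its part of degree $k$ is the weight space $W_kH^k(Y)$. It is therefore independent of $\overline Y$ and preserved by pullback under all morphisms. The description through $\overline Y$ shows that $H_{\mathrm{pure}}(Y)$ is a subalgebra, satisfies the K\"unneth formula, and contains the cycle classes of closed subvarieties. It also shows that $H_{\mathrm{pure}}(Y)\to H_{\mathrm{pure}}(Y')$ is surjective for every dense open $Y'\subseteq Y$.

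\begin{proposition}\label{P:smooth}
If $A$ is smooth and $\tau$ is injective, then $\tau$ is surjective.
\end{proposition}

\begin{proof}
We use the notation of Proposition \ref{P:inverse}. Suppose that $Z=A^N\setminus\Omega$ is nonempty, and let $c\ge1$ be its codimension. For finite $F$ put
\[U_F=\{y\in A^F:y|_{gN}\in\Omega\text{ whenever }gN\subseteq F\},\]
a dense open subset of $A^F$. Taking direct limits along the coordinate projections, define
\[\mathcal H=\varinjlim H^*(A^F)=H^*(A)^{\otimes\Gamma},\qquad\mathcal H_U=\varinjlim H^*(U_F).\]
We have morphisms $\tau_F\colon A^{FM}\to U_F$ and $\Phi_F\colon U_{FN}\to A^F$, and their compositions in either order are coordinate projections. So $\tau^*\colon\mathcal H_U\to\mathcal H$ is an equivariant isomorphism of algebras that identifies the pure parts. Let $\theta\colon\mathcal H\to\mathcal H$ be restriction to $\mathcal H_U$ followed by this isomorphism. Then $\theta$ maps the subalgebra $H_{\mathrm{pure}}(A)^{\otimes\Gamma}$ onto itself. By Lemma \ref{L:hopf}, it is injective on that subalgebra.

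Let $\mathcal D$ be the set of subsets of $A^\Gamma$ of the form $\{y:y|_{gN}\in Z'\}$, where $g\in\Gamma$ and $Z'$ is a component of $Z$ of codimension $c$. A nonempty proper subset of $A^\Gamma$ cannot be determined by each of two disjoint sets of coordinates. So $\Gamma$ acts on $\mathcal D$ with finite stabilizers, and the permutation module $\QQ\mathcal D$ is nonzero and projective.

Since $A^F$ is smooth, its cohomology with supports in $A^F\setminus U_F$ vanishes in degrees less than $2c$. In degree $2c$ it has a basis indexed by the components of codimension $c$, and the projections respect these bases. We take the direct limit of the long exact sequences of the pairs $(A^F,U_F)$. This shows that $\theta$ is bijective in degrees less than $2c-1$, and gives an exact sequence of $\QQ(\Gamma)$-modules
\[0\longrightarrow\mathcal H^{2c-1}\xrightarrow{\ \theta\ }\mathcal H^{2c-1}\longrightarrow\QQ\mathcal D\xrightarrow{\ \mathrm{cl}\ }\mathcal H^{2c}\xrightarrow{\ \theta\ }\mathcal H^{2c}.\]
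The image of $\mathrm{cl}$ is spanned by cycle classes, so it lies in the pure part, where $\theta$ is injective. Hence $\mathrm{cl}=0$.

Being bijective in lower degrees, $\theta$ maps the decomposable part of $\mathcal H^{2c-1}$ onto itself. If $B$ is the module of indecomposables of degree $2c-1$, we obtain an exact sequence
\[0\longrightarrow B\longrightarrow B\longrightarrow\QQ\mathcal D\longrightarrow0.\]
It splits, and $B$ is finitely generated by (ii). This contradicts Lemma \ref{L:cancel}. So $\Omega=A^N$, and $\tau$ is surjective.
\end{proof}

\section{Proof of the Main Theorem}\label{S:main}

It remains to deal with singularities. Until Theorem \ref{T:main}, assume that $A$ is normal and $\tau$ is injective, and keep the notation of Proposition \ref{P:inverse}. Let $V$ be the smooth locus of $A$, and for $x\in A^\Gamma$ put
\[s(x)=\{g\in\Gamma:x(g)\notin V\}.\]

\begin{lemma}\label{L:sing}
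For every $x\in A^\Gamma$,
\[s(\tau(x))\subseteq s(x)M^{-1},\qquad s(x)\subseteq s(\tau(x))N^{-1}.\]
Moreover, $\tau(V^\Gamma)=V^\Gamma$ and $V^N\subseteq\Omega$.
\end{lemma}

\begin{proof}
A retract of a smooth germ is smooth, because the infinitesimal lifting property passes to retracts. Let $y=\tau(x)$ and $g\in\Gamma$. Write $x^a$ and $y^a$ for the configurations obtained by changing the coordinate at $g$ to $a$.

We have $y^a\in U$ for all $a$ in an open neighborhood of $y(g)$. On that neighborhood, $a\mapsto\Phi(y^a)|_{gM}$ is a morphism with left inverse $\mu$. So $y(g)$ is a smooth point if $x|_{gM}$ is. Likewise, $a\mapsto\tau(x^a)|_{gN}$ has left inverse $\varphi$, so $x(g)$ is a smooth point if $y|_{gN}$ is. This proves the two inclusions.

In particular, $\tau$ restricts to an injective algebraic cellular automaton on $V^\Gamma$, which is surjective by Proposition \ref{P:smooth}. Thus $V^\Gamma\subseteq U$, and so $V^N\subseteq\Omega$.
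\end{proof}

We measure sets by the virtual Poincar\'e polynomial, which is obtained from the weight filtration on compactly supported cohomology (see \cite{PS}). It assigns to each constructible set $C$ a polynomial $[C]\in\ZZ[t]$. It is additive on disjoint unions, multiplicative on products, and invariant under bijective morphisms. If $C$ is nonempty, then $[C]$ has degree $2\dim C$, and its leading coefficient is the number of components of top dimension.

\begin{definition}
A \emph{cylinder} is a set $\mathcal C=C\times V^{E^c}$, where $E\subseteq\Gamma$ is finite and $C\subseteq A^E$ is constructible. Its \emph{mass} is
\[m(\mathcal C)=[C]/[V]^{|E|}\in\QQ[[t^{-1}]].\]
\end{definition}

Mass does not depend on the choice of $E$. It is finitely additive and $\Gamma$-invariant. Write $\ord$ for the order of vanishing in $t^{-1}$. If $\mathcal C$ is nonempty, then $\ord m(\mathcal C)$ is twice the codimension of $C$, and the first nonzero coefficient is positive.

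\begin{lemma}\label{L:mass}
If $\mathcal C$ is a cylinder, then so is $\tau(\mathcal C)$, and $m(\tau(\mathcal C))=m(\mathcal C)$.
\end{lemma}

\begin{proof}
Write $\mathcal C=C\times V^{E^c}$, and put $G_0=EM^{-1}$ and $G=G_0N^{-1}N$. Every $y\in\tau(\mathcal C)$ has $s(y)\subseteq G_0$. For $y$ with $s(y)\subseteq G_0$, Lemma \ref{L:sing} shows that the conditions $y\in U$ and $\Phi(y)\in\mathcal C$ need only be tested on the windows $gN$ with $g\in G_0N^{-1}$. So $\tau(\mathcal C)=C'\times V^{G^c}$ for a constructible set $C'\subseteq A^G$.

Fix $b\in V^{G^c}$. For $g\notin G$, the set $gM$ is disjoint from $E$, so we may define
\[W=\{w\in V^{E^c}:\mu(w|_{gM})=b(g)\text{ for all }g\notin G\}.\]
Two elements of $W$, extended by points of $V^E$, have images that agree off $G$. They therefore agree off $GN^{-1}$. Thus $W$ may be regarded as a closed subvariety of $V^{GN^{-1}\setminus E}$. The map $(a,w)\mapsto\tau(a,w)|_G$ is a bijective morphism $C\times W\to C'$. Since $\tau(V^\Gamma)=V^\Gamma$, the same formula gives a bijective morphism $V^E\times W\to V^G$. Hence
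\[[C']=[C][W],\qquad[V]^{|G|}=[V]^{|E|}[W],\]
and the lemma follows by dividing.
\end{proof}

The total mass of the configurations with finite $s(x)$ is infinite, so Lemma \ref{L:mass} does not yet give surjectivity. We compare the logarithm of the mass per site instead.

\begin{proposition}\label{P:normal}
If $A$ is normal and $\tau$ is injective, then $\Omega=A^N$. In particular, $\tau$ is surjective.
\end{proposition}

\begin{proof}
For finite $K,K'\subseteq\Gamma$, put
\begin{align*}
w(K,K')&=m\{x:s(x)=K,\ s(\tau(x))=K'\},\\
\Xi(K,K')&=m\{x:s(x)\subseteq K,\ s(\tau(x))\subseteq K'\}=\sum_{J\subseteq K,\,J'\subseteq K'}w(J,J').
\end{align*}
These sets are cylinders, and $w(\varnothing,\varnothing)=1$. By Lemma \ref{L:sing}, $w(K,K')=0$ unless
\begin{equation}\label{E:support}
K'\subseteq KM^{-1}\quad\text{and}\quad K\subseteq K'N^{-1}.
\end{equation}
Since $\ord w(K,K')\ge2|K|$, it follows that
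\begin{equation}\label{E:order}
\ord w(K,K')\ge\frac{2(|K|+|K'|)}{1+|M|}.
\end{equation}
In particular, $\Xi(K,K')$ has constant term $1$. Define $u$ by M\"obius inversion from
\[\log\Xi(K,K')=\sum_{J\subseteq K,\,J'\subseteq K'}u(J,J').\]
Expanding the logarithm gives
\[u(K,K')=\sum_{r\ge1}\frac{(-1)^{r-1}}r\sum w(J_1,J_1')\cdots w(J_r,J_r'),\]
where the inner sum is over pairs $(J_i,J_i')\ne(\varnothing,\varnothing)$ with $\bigcup J_i=K$ and $\bigcup J_i'=K'$. Hence $u$ also satisfies \eqref{E:order}, and it vanishes unless \eqref{E:support} holds and both $K$ and $K'$ are nonempty.

Join $g,h\in\Gamma$ by an edge when $gM^{-1}M$ meets $hM^{-1}M$. This graph is locally finite and invariant under left translation. The set defining $\Xi(K,K')$ consists of those $x\in A^K\times V^{K^c}$ with $\tau(x)(g)\in V$ for all $g\in KM^{-1}\setminus K'$. If $K\cup K'$ splits into two parts with no edge between them, these conditions split into two families involving disjoint sets of coordinates. So $\Xi$ is the product of its values on the two parts, and the same holds for all subsets of $K$ and $K'$. By M\"obius inversion, $u(K,K')=0$ unless $K\cup K'$ is connected.

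Together with \eqref{E:order}, this shows that only finitely many terms contribute to each power of $t^{-1}$ in the series
\[f(g,h)=\sum_{K\ni g,\ K'\ni h}\frac{u(K,K')}{|K||K'|},\]
even after summing over one of the variables $g,h$. As $f(e,h)=f(h^{-1},e)$, we have $\sum_hf(e,h)=\sum_gf(g,e)$. That is,
\begin{equation}\label{E:transport}
\sum_{K\ni e}\frac{u_1(K)}{|K|}=\sum_{K'\ni e}\frac{u_2(K')}{|K'|},
\end{equation}
where $u_1(K)=\sum_{K'}u(K,K')$ and $u_2(K')=\sum_Ku(K,K')$.

We now compute both sides. Let $\alpha=\log([A]/[V])$. By \eqref{E:support},
\[\sum_{J\subseteq K}u_1(J)=\log\Xi(K,KM^{-1})=\log m(A^K\times V^{K^c})=\alpha|K|.\]
So $u_1$ equals $\alpha$ on singletons and vanishes on all other sets. The left side of \eqref{E:transport} is therefore $\alpha$.

For the right side, put $z(J)=m\{y\notin U:s(y)=J\}$. This is the mass of a cylinder, because $V^N\subseteq\Omega$, and $z(\varnothing)=0$. Suppose that $\Omega\ne A^N$. Extending a point of $A^N\setminus\Omega$ by smooth coordinates shows that some $z(J)$ is nonzero. Let $d\ge1$ be the least order of any $z(J)$. By Lemma \ref{L:mass},
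\begin{align*}
\sum_{J\subseteq K'}u_2(J)&=\log\Xi(K'N^{-1},K')=\log m\{y\in U:s(y)\subseteq K'\}\\
&=\log\Bigl(\exp(\alpha|K'|)-\sum_{J\subseteq K'}z(J)\Bigr)\equiv\alpha|K'|-\sum_{J\subseteq K'}z(J)\pmod{t^{-d-1}}.
\end{align*}
Thus, modulo $t^{-d-1}$, we have $u_2(K')\equiv\alpha-z(K')$ for singletons and $u_2(K')\equiv-z(K')$ for larger sets. Now \eqref{E:transport} gives
\[\sum_{K'\ni e}\frac{z(K')}{|K'|}\equiv0\pmod{t^{-d-1}}.\]
The coefficient of $t^{-d}$ in each $z(K')$ is nonnegative. By the choice of $d$ and translation invariance, it is positive for some $K'\ni e$. This is a contradiction.
\end{proof}

\begin{theorem}\label{T:main}
Let $\Gamma$ be a group and $A$ an irreducible complex algebraic variety. Every injective algebraic cellular automaton $\tau\colon A^\Gamma\to A^\Gamma$ is surjective. If $A$ is normal, then $\tau^{-1}$ is an algebraic cellular automaton.
\end{theorem}

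\begin{proof}
For normal $A$, both statements follow from Propositions \ref{P:inverse} and \ref{P:normal}. In general, let $p\colon\widetilde A\to A$ be the normalization, which is finite, birational and surjective. The variety $\widetilde A^M$ is normal and $\mu\circ p^M$ is dominant. So there is a morphism $\widetilde\mu\colon\widetilde A^M\to\widetilde A$ with $p\circ\widetilde\mu=\mu\circ p^M$. The associated automaton satisfies
\[p^\Gamma\circ\widetilde\tau=\tau\circ p^\Gamma.\]
Conditions (a) and (b) of Section \ref{S:inverse} pass from $\tau$ to $\widetilde\tau$ because $p$ is birational, and (c) passes because $p$ is finite. By Proposition \ref{P:inverse}, $\widetilde\tau$ is injective. By Proposition \ref{P:normal}, it is surjective. Since $p^\Gamma$ is surjective, so is $\tau$.
\end{proof}

\section{Direct Finiteness and the Role of the Hypotheses}

The theorem gives a nonlinear form of Kaplansky's theorem. It removes, in characteristic zero, the hypothesis on the group from the direct finiteness result of \cite{Phung} for polynomial rules.

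\begin{cor}
Let $\Gamma$ be a group, $k$ a field of characteristic zero, and $r\ge1$. If $\sigma,\tau$ are cellular automata on $(k^r)^\Gamma$ with polynomial local rules and $\sigma\circ\tau=\mathrm{id}$, then $\tau\circ\sigma=\mathrm{id}$.
\end{cor}

\begin{proof}
Since $k$ is infinite, both equations are identities between polynomials. The coefficients generate a field that embeds in $\CC$, so we may assume that $k=\CC$. Then $\tau$ is injective, hence bijective by Theorem \ref{T:main}, and $\sigma$ is its inverse.
\end{proof}

Each hypothesis of Theorem \ref{T:main} excludes a problem of a different nature. Without irreducibility, the statement for a given $\Gamma$ would include Gottschalk's surjunctivity for $\Gamma$, by taking $A$ finite. Over a field of characteristic $p$, its linear case would include the stable finiteness of $\mathbb F_p(\Gamma)$. Our proof addresses neither. It uses irreducibility to obtain a single function field, and characteristic zero to realize that field as a field of complex random variables.

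\section{Questions and Conjectures}

The rank of Section \ref{S:rank} is defined by differentiation, whereas the mean dimensions in \cite{Hayes,LiLiang} are topological invariants. We do not know whether Theorem \ref{T:main} has a topological counterpart.

\begin{question}
Let $A$ be a closed connected manifold and $\Gamma$ an arbitrary group. Is every continuous, injective, equivariant map $A^\Gamma\to A^\Gamma$ surjective?
\end{question}

For residually finite groups the answer is yes, by invariance of domain applied to the periodic configurations. In general, one would need a substitute for Proposition \ref{P:rank}.

\begin{question}
Does Theorem \ref{T:main} hold when $A$ is connected but reducible?
\end{question}

Finally, Gromov \cite{Gromov1} also asked for algebraic versions of the Garden of Eden theorem. Recall that $\tau$ is \emph{pre-injective} if distinct configurations that differ in finitely many coordinates have distinct images. For amenable groups and complete irreducible alphabets, pre-injectivity implies surjectivity \cite{CCP2}.

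\begin{question}
Does this remain true for irreducible alphabets that are not complete?
\end{question}

Our arguments do not apply directly, since a pre-injective automaton need not have a rational inverse.

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{Injective endomorphisms of varieties and schemes}, Pacific J. Math. 31 (1969), 1--7.

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. 9 (1999), 29--66.

\bibitem{Borel} A. Borel, \emph{Injective endomorphisms of algebraic varieties}, Arch. Math. 20 (1969), 531--537.

\bibitem{CC1} T. Ceccherini-Silberstein and M. Coornaert, \emph{Injective linear cellular automata and sofic groups}, Israel J. Math. 161 (2007), 1--15.

\bibitem{CC2} T. Ceccherini-Silberstein and M. Coornaert, \emph{On algebraic cellular automata}, J. London Math. Soc. 84 (2011), 541--558.

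\bibitem{CCP1} T. Ceccherini-Silberstein, M. Coornaert and X. K. Phung, \emph{On injective endomorphisms of symbolic schemes}, Comm. Algebra 47 (2019), 4824--4852.

\bibitem{CCP2} T. Ceccherini-Silberstein, M. Coornaert and X. K. Phung, \emph{On the Garden of Eden theorem for endomorphisms of symbolic algebraic varieties}, Pacific J. Math. 306 (2020), 31--66.

\bibitem{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986), 189--215.

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{Elek} G. Elek, \emph{On the analytic zero divisor conjecture of Linnell}, Bull. London Math. Soc. 35 (2003), 236--238.

\bibitem{Gott} W. Gottschalk, \emph{Some general dynamical notions}, in Recent Advances in Topological Dynamics, Lecture Notes in Math. 318, Springer, 1973, 120--125.

\bibitem{Gromov1} M. Gromov, \emph{Endomorphisms of symbolic algebraic varieties}, J. Eur. Math. Soc. 1 (1999), 109--197.

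\bibitem{Gromov2} M. Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps I}, Math. Phys. Anal. Geom. 2 (1999), 323--415.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem{Hayes} B. Hayes, \emph{Metric mean dimension for algebraic actions of sofic groups}, Trans. Amer. Math. Soc. 369 (2017), 6853--6897.

\bibitem{Kap} I. Kaplansky, \emph{Fields and Rings}, University of Chicago Press, 1969.

\bibitem{KP} R. Koteck\'y and D. Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986), 491--498.

\bibitem{LiLiang} H. Li and B. Liang, \emph{Mean dimension, mean rank, and von Neumann--L\"uck rank}, J. Reine Angew. Math. 739 (2018), 207--240.

\bibitem{LiLiang2} H. Li and B. Liang, \emph{Sofic mean length}, Adv. Math. 353 (2019), 802--858.

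\bibitem{Luck} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{Marker} D. Marker, \emph{Model Theory: An Introduction}, Springer, 2002.

\bibitem{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge Structures}, Springer, 2008.

\bibitem{Phung} X. K. Phung, \emph{A geometric generalization of Kaplansky's direct finiteness conjecture}, Proc. Amer. Math. Soc. 151 (2023), 2863--2871.

\bibitem{Weiss} B. Weiss, \emph{Sofic groups and dynamical systems}, Sankhy\=a Ser. A 62 (2000), 350--359.

\end{thebibliography}
\end{document}
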